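\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\J{{\mathsf J}}
\def\D{{\mathcal D}}
\def\Oo{{\mathcal O}}

\begin{document}

\title[Stark--Wannier operators]{Singular spectrum for Stark--Wannier
operators at every irrational electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator $H=-d^2/dx^2-Fx+V$, where $V$ is a real $1$-periodic
measure. If $V$ has an atom, we show that the spectrum of $H$ is purely
singular for every $F\notin\pi^2\Q$, with no Diophantine condition. It follows
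that the Kronig--Penney model in a constant electric field has absolutely
continuous spectrum if and only if $F\in\pi^2\Q$. The singularity result also
covers the integrable potentials with Fourier coefficients $(\log l)^{-\beta}$,
$0<\beta<1/2$, and the bound $1/2$ cannot be increased. For the Kronig--Penney
model with coupling constant outside a countable set, we prove that the
spectrum is purely absolutely continuous for all $F\in\pi^2\Q$ and purely
singular continuous for a dense $G_\delta$ set of fields.
\end{abstract}

\maketitle

\section{Introduction}

Consider in $L^2(\R)$ the Stark--Wannier operator
$$H=H_0+V,\qquad H_0=-\frac{d^2}{dx^2}-Fx.$$
Here $F>0$ is the electric field and $V$ is a real, locally finite,
$1$-periodic measure. We write $e(x)=e^{2\pi ix}$, $\T=\R/\Z$ and
$\hat V(l)=\int_{[0,1)}e(-lx)\,dV(x)$. The main example is the Kronig--Penney
model
\begin{equation}\label{eq:KP}
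H(F,\lambda)=-\frac{d^2}{dx^2}-Fx+\lambda\sum_{n\in\Z}\delta(x-n).
\end{equation}

For regular $V$ the absolutely continuous spectrum of $H$ is $\R$ (see
\cite{CK} and the references there). Perelman \cite{P1} proved this for all
$V\in L^1(\T)\cap H^{-1/2}(\T)$. For the more singular arrays of $\delta'$
interactions the absolutely continuous spectrum is empty \cite{AEL}, \cite{Ex}.
The operator \eqref{eq:KP} lies at the border between these cases, and its
spectral type has been discussed since the work of Berezhkovskii and
Ovchinnikov \cite{BO}, who predicted localization. Ao \cite{Ao} argued that the
answer depends on the size of $F/\lambda^2$ and on a resonance condition for
$F$. The formal analysis of Buslaev \cite{Bu} singled out the condition
$F\in\pi^2\Q$. Frank and Larson \cite{FL} proved that if $\pi^2/(3F)=a/q$ with
coprime positive integers $a,q$, then $H(F,\lambda)$ satisfies
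\begin{equation}\label{eq:FL}
\sigma_{\rm ac}=\R,\qquad \sigma_{\rm sc}=\emptyset,\qquad
\sigma_{\rm pp}\subset\lambda+\frac Fq\Z .
\end{equation}
They also determined the spectral type for random coupling constants, and they
left the case $F\notin\pi^2\Q$ of \eqref{eq:KP} open. For integrable potentials
with Fourier coefficients $(\log l)^{-\beta}$, $0<\beta<1/2$, Perelman
\cite{P2} obtained purely singular spectrum for suitable $F$, after adding a
suitable slowly growing non-periodic term.

Our purpose is to decide the existence of absolutely continuous spectrum for
{\it every} $F\notin\pi^2\Q$, with no auxiliary perturbation. We assume that
there are $\beta\in[0,1/2)$ and $c,C>0$ such that for all large integers $k$
\begin{equation}\label{eq:H1}
\sum_{2^k\le l<2^{k+1}}\frac{|\hat V(l)|^2}{l}\ge c\,k^{-2\beta},
\end{equation}
and such that some complex measure $V_k$ on $\T$ satisfies
\begin{equation}\label{eq:H2}
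|V_k|(\T)\le Ck^{-\beta},\qquad \hat V_k(l)=\hat V(l)\quad\text{for }
2^k\le l<2^{k+1}.
\end{equation}
The main result is the following

\begin{thm}
Assume \eqref{eq:H1} and \eqref{eq:H2}. Then for every $F\notin\pi^2\Q$ we have
$\sigma(H)=\R$ and $\sigma_{\rm ac}(H)=\emptyset$.
\end{thm}

By Wiener's theorem, the averages of $|\hat V(l)|^2$ over $[2^k,2^{k+1})$ tend
to $\sum_{x\in\T}|V(\{x\})|^2$. Hence every periodic measure with an atom
satisfies the assumptions, with $\beta=0$ and $V_k=V$. Together with
\eqref{eq:FL} this gives

\begin{cor}
Let $\lambda\ne0$. Then $H(F,\lambda)$ has absolutely continuous spectrum if
and only if $F\in\pi^2\Q$.
\end{cor}

A second example is $V(x)=\sum_{l\ge2}(\log l)^{-\beta}\cos2\pi lx$, $\beta>0$.
This function is integrable because its coefficients are eventually convex
\cite[Chapter V]{Z}. We obtain $V_k$ by a smooth cut-off of its Fourier series
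to $l\asymp2^k$. So for $\beta<1/2$ the spectrum is purely singular whenever
$F\notin\pi^2\Q$. For $\beta>1/2$ we have $V\in H^{-1/2}(\T)$, and
$\sigma_{\rm ac}(H)=\R$ by \cite{P1}.

Dimassi and Petkov \cite{DP} commute a
Stark Hamiltonian with the finite shift $U_\tau f(x)=f(x+\tau)$ rather than
with its generator. They let $\tau\to0$ and obtain a trace formula for crossed
magnetic and electric fields. We keep $\tau$ finite and write the relation
$[U_\tau,H_0]=-F\tau U_\tau$ in the form
\begin{equation}\label{eq:shift}
U_\tau^{-1}(H-F\tau)U_\tau=H_0+V(\cdot-\tau).
\end{equation}
Thus the energy $F\tau$ becomes the position $\tau\in\T$ of the crystal. The
point where the particle resonates with the $l$-th harmonic of $V$ no longer
moves with the energy, and this resonance depends on $\tau$ only through
$e(l\tau)$. In Section 2 we deduce that, up to summable errors, the transfer
matrices obey a Szeg\H o recursion in the variable $e(\tau)$. Reductions to a
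discrete system are due to Buslaev \cite{Bu}, Perelman \cite{P2} and Frank and
Larson \cite{FL}. The one in \cite{FL} contains a phase which is only shown to
be $\Oo(l^{-3/4})$. We need a phase which is $\Oo(l^{-1})$ and independent of
the energy, so we give a full proof.

In Sections 3 and 4 we treat the circle of shifts as a probability space and
prove a law of large numbers for the recursion. It is modelled on the result of
Kiselev, Last and Simon \cite{KLS} for random decaying potentials. Independence
is replaced by analyticity in $e(\tau)$ and by a fourth moment bound for cubic
Weyl sums (see \cite{HLS} for another use of Weyl sums in the study of transfer
matrices). For sums of length $L$ our bound loses a factor $(\log L)^{1/2}$.
However, a single good rational approximation of $\pi^2/F$ makes it valid on a
number of consecutive dyadic scales proportional to $\log L$, and this absorbs
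the loss. For this reason no Diophantine condition is needed. Theorem 1 is
proved in Section 5.

In Section 6 we turn to the eigenvalues allowed by \eqref{eq:FL}. We show that
they can occur only for a discrete set of $\lambda$. Combining this with
Theorem 1, we find that for all but countably many $\lambda$ the spectrum of
$H(F,\lambda)$ is purely singular continuous for a dense $G_\delta$ set of $F$.
In particular, the localization predicted at weak fields fails for generic $F$
in the sense of Baire.

\section{Representation of the transfer matrices}

Subtracting a constant from $H$, we assume that $\hat V(0)=0$. By
\eqref{eq:shift} with $\tau=1$, the operators $H$ and $H-F$ are unitarily
equivalent. So it suffices to study the energies $F\tau$, $\tau\in[0,1]$. In
this section the constants depend only on $F$ and on an upper bound for
$|V|(\T)$.

We identify real $2\times2$ matrices with real-linear maps of $\C$, and we
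denote complex conjugation by $\J$. Set
$$\phi(t)=\tfrac43\sqrt F\,t^{3/2},\qquad t_l=\frac{\pi^2l^2}{F},\qquad
n_l=\lceil t_{l-1/2}\rceil,\qquad\omega=\frac{\pi^2}{3F}.$$
Then
\begin{equation}\label{eq:res}
\phi'(t_l)=2\pi l,\qquad\phi''(t_l)=\frac F{\pi l},\qquad
\phi(t_l)-2\pi lt_l=-2\pi\omega l^3.
\end{equation}
Let $\zeta$ be the solution of the Airy equation $H_0\zeta=0$ such that, as
$t\to+\infty$,
$$\zeta=(Ft)^{-1/4}e^{i\phi/2}\bigl(1+\Oo(t^{-3/2})\bigr),\qquad
\zeta'=i(Ft)^{1/4}e^{i\phi/2}\bigl(1+\Oo(t^{-3/2})\bigr).$$
Following \eqref{eq:shift}, we compare a real solution $\psi$ of
$H\psi=F\tau\psi$ with $U_\tau\zeta$. Define $u(x)\in\C$ by
$$\psi(x)=2\Re\bigl(\overline{u(x)}\zeta(x+\tau)\bigr),\qquad
\psi'(x-0)=2\Re\bigl(\overline{u(x)}\zeta'(x+\tau)\bigr).$$
Then $2iu=\psi\,U_\tau\zeta'-\psi'\,U_\tau\zeta$, and therefore
\begin{equation}\label{eq:u}
u(x)=u(x')+\int_{[x',x)}{\mathcal N}(s+\tau)u(s)\,dV(s),\qquad
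{\mathcal N}=\frac i2\bigl(|\zeta|^2+\zeta^2\J\bigr).
\end{equation}
The maps $u(x')\mapsto u(x)$ have determinant one, since Wronskians are
constant. We have $n_{l+1}-n_l\asymp l$ and ${\mathcal N}(t)=\Oo(t^{-1/2})$.
Thus Gronwall's inequality gives $|u(x)|\asymp|u(n_l)|$ on $[n_l,n_{l+1}]$, and
for large $l$
\begin{equation}\label{eq:L2}
\int_{n_l}^{n_{l+1}}\psi^2dx\asymp|u(n_l)|^2,\qquad
\int_{n_l}^{n_{l+1}}(\psi')^2dx\le Cl^2|u(n_l)|^2.
\end{equation}

The functions $u$ of two independent solutions cannot both tend to zero, so the
limit point case holds at $+\infty$. Near $-\infty$ the term $-Fx$ is
confining, and $V$ is infinitesimally form bounded with respect to $-d^2/dx^2$.
Hence the limit point case holds there too, and the Dirichlet operator on
$(-\infty,0)$ has compact resolvent. For Weyl theory with measure coefficients
we refer to \cite{ET}.

Let $T_l(\tau)$ be the map $u(n_l)\mapsto u(n_{l+1})$.

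\begin{prop}
There exist real numbers $\kappa_l=\Oo(l^{-1})$, independent of $\tau$, and
matrices $Q_l(\tau)=1+\Oo(l^{-1})$ such that, uniformly in $\tau\in[0,1]$,
\begin{equation}\label{eq:red}
Q_{l+1}^{-1}T_lQ_l=\exp\bigl(\gamma_le(l\tau)\J+i\kappa_l\bigr)+\Oo(l^{-9/8}),
\qquad\gamma_l=\frac{e^{3\pi i/4}}{\sqrt{2Fl}}\,\overline{\hat V(l)}\,
e(-\omega l^3).
\end{equation}
\end{prop}

\begin{proof}
We take $l$ large and work in the zone $|t-t_l|\le\pi^2l/F+\Oo(1)$. It contains
the points $n+\tau$ with $n_l\le n\le n_{l+1}$.

{\it Step 1: one period.} Put $\phi_s(t)=\phi(t+s)-\phi(t)$. For $0\le s<1$ we
have
$${\mathcal N}(t+s)=N_s+\Oo(l^{-3}),\qquad
N_s=\frac i{\phi'(t)}\bigl(1+e^{i\phi(t)+i\phi_s(t)}\J\bigr),\qquad N_s^2=0.$$
Iterating \eqref{eq:u} twice, we obtain $u(n+1)=M(n+\tau)u(n)$ with
\begin{align*}
M(t)&=\exp\Bigl(\int N_s\,dV(s)+\frac12\iint_{s'<s}[N_s,N_{s'}]\,dV(s)dV(s')
\Bigr)+\Oo(l^{-3})\\
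&=\exp\bigl(b(t)e^{i\phi(t)}\J+i\rho(t)\bigr)+\Oo(l^{-3}).
\end{align*}
Here the integrals are over $[0,1)$ and, since $\hat V(0)=0$,
\begin{align*}
b&=\frac i{\phi'}\int e^{i\phi_s}dV(s)+\frac1{(\phi')^2}\iint_{s'<s}
(e^{i\phi_s}-e^{i\phi_{s'}})\,dV(s)dV(s'),\\
\rho&=\frac1{(\phi')^2}\iint_{s'<s}\sin(\phi_s-\phi_{s'})\,dV(s)dV(s').
\end{align*}
Since $\partial_t^j\phi_s=\Oo(l^{-j})$ for $j\ge1$ and
$\phi_s(t_l)=2\pi ls+\Oo(l^{-1})$, we get
\begin{equation}\label{eq:symb}
b^{(j)}=\Oo(l^{-1-j}),\qquad\rho^{(j)}=\Oo(l^{-2-j}),\qquad
b(t_l)=\frac{i\,\overline{\hat V(l)}}{2\pi l}+\Oo(l^{-2}).
\end{equation}

{\it Step 2: the non-resonant part.} Fix an even $\chi\in C_0^\infty(-2,2)$
with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Set
$$W=l^{5/8},\qquad\chi_l(t)=\chi\Bigl(\frac{t-t_l}W\Bigr),\qquad
d=W+|t-t_l|.$$
The function $\nu=\phi_1$ satisfies
\begin{equation}\label{eq:nu}
\nu(t)=2\pi l+\frac F{\pi l}(t-t_l)+\Oo(l^{-1}).
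\end{equation}
Hence $|e^{i\nu}-1|\asymp d/l$ in the part of the zone where $|t-t_l|\ge W/2$.
Define
$$P_0=\frac{(1-\chi_l)b}{e^{i\nu}-1},\qquad
P_{j+1}(t)=-\frac{e^{i\nu(t)}\bigl(P_j(t+1)-P_j(t)\bigr)}{e^{i\nu(t)}-1},
\quad j=0,1,$$
and $P=e^{i\phi}(P_0+P_1+P_2)$. These functions vanish for $|t-t_l|\le W/2$,
and the definitions agree where two zones overlap. By induction,
$P_j^{(m)}=\Oo\bigl(d^{-1-m}(l/d^2)^j\bigr)$. With $B=be^{i\phi}$, the
construction gives
\begin{align*}
D:=P(t+1)-P(t)&=(1-\chi_l)B+e^{i\phi+i\nu}\bigl(P_2(t+1)-P_2(t)\bigr)\\
&=(1-\chi_l)B+\Oo(l^2d^{-6}).
\end{align*}
For small complex numbers $P,D,B$ we have
\begin{align*}
e^{-(P+D)\J}e^{B\J}e^{P\J}={}&\exp\Bigl((B-D)\J+
i\Im\bigl((2B-D)\bar P-D\bar B\bigr)\Bigr)\\
&+\Oo\bigl((|B|+|D|)(|B|+|D|+|P|)^2\bigr).
\end{align*}
Indeed, the two expressions agree to second order by the Campbell--Hausdorff
formula, and they coincide when $B=D=0$. In our case
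$$\Im(B\bar P)=\tfrac12(1-\chi_l)|b|^2\cot(\nu/2)+\Oo(d^{-3}).$$
Using $d\le Cl$, we conclude that
\begin{equation}\label{eq:step}
e^{-P(t+1)\J}M(t)e^{P(t)\J}=\exp\bigl(\chi_lB\J+i\kappa(t)\bigr)
+\Oo(l^2d^{-6}+d^{-3}),
\end{equation}
where $\kappa=\rho+\frac12(1-\chi_l^2)|b|^2\cot(\nu/2)$. The sum of the
remainders over $t=n+\tau$, $n_l\le n<n_{l+1}$, is
$\Oo(l^2W^{-5}+W^{-2})=\Oo(l^{-9/8})$. We put $Q_l=e^{P(n_l+\tau)\J}$.

{\it Step 3: the product over the zone.} We have $\kappa=\Oo(l^{-1}d^{-1})$ and
$\kappa'=\Oo(l^{-1}d^{-2})$. Therefore
$\sum_n|\kappa(n+\tau)|=\Oo(l^{-1}\log l)$ and
$$\sum_n\kappa(n+\tau)=\kappa_l+\Oo(l^{-1}W^{-1}),\qquad
\kappa_l:=\int_{|s|\le\pi^2l/F}\kappa(t_l+s)\,ds.$$
The cotangent is odd, so \eqref{eq:symb} and \eqref{eq:nu} give
$\kappa(t_l+s)+\kappa(t_l-s)=\Oo(l^{-2})$. Hence $\kappa_l=\Oo(l^{-1})$.

Let $c_n=(\chi_lB)(n+\tau)$ and $S=\sum c_n$. Then $\sum|c_n|=\Oo(W/l)$, and
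$(W/l)^3=l^{-9/8}$. Multiplying the relations \eqref{eq:step}, we find
\begin{equation}\label{eq:prod}
Q_{l+1}^{-1}T_lQ_l=1+S\J+\tfrac12|S|^2+i\Im\sum_{n'<n}c_n\bar c_{n'}
+i\kappa_l+\Oo(l^{-9/8}).
\end{equation}
Put $s_n=n+\tau-t_l$ and $g(s)=\chi(s/W)e^{iFs^2/(2\pi l)}$. By \eqref{eq:res}
and Taylor's formula, for $|s_n|\le2W$,
$$c_n=e(l\tau-\omega l^3)\bigl(b(t_l)+b'(t_l)s_n\bigr)g(s_n)+\Oo(W^2l^{-3}).$$
The function $g$ is even and $g^{(j)}=\Oo((W/l)^j)$. Since $W^2/l=l^{1/4}$,
integration by parts in the Fresnel integral gives
$\int g=e^{i\pi/4}\pi\sqrt{2l/F}+\Oo(l^{-\infty})$. By the midpoint rule,
$$S=e(l\tau-\omega l^3)\,b(t_l)\int g+\Oo(W^3l^{-3})
=\gamma_le(l\tau)+\Oo(l^{-9/8}).$$
Comparing the double sum with an integral, we also get
$$\sum_{n'<n}c_n\bar c_{n'}=|b(t_l)|^2\iint_{s'<s}g(s)\overline{g(s')}\,ds\,ds'
+\Oo(W^3l^{-3}+Wl^{-2}).$$
The substitution $(s,s')\mapsto(-s',-s)$ shows that this integral is real. Now
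\eqref{eq:red} follows from \eqref{eq:prod}.
\end{proof}

We remove $\kappa_l$ by a rotation. Let $\Theta_{l+1}-\Theta_l=\kappa_l$,
$\Theta_l\in\R$, and set $\alpha_l=e^{-2i\Theta_l}\gamma_l$, $z=e(\tau)$. Then
\begin{equation}\label{eq:G}
\tilde T_l:=e^{-i\Theta_{l+1}}Q_{l+1}^{-1}T_lQ_le^{i\Theta_l}
=G_l+\Oo(l^{-9/8}),\qquad G_l=\frac{1+\alpha_lz^l\J}{\sqrt{1-|\alpha_l|^2}}.
\end{equation}
Here $\det G_l=1$. The numbers $\alpha_l$ do not depend on $\tau$, and
\begin{equation}\label{eq:alpha}
\alpha_l=a_l\overline{\hat V(l)}\,e(-\omega l^3),\qquad
|a_l|=(2Fl)^{-1/2},\qquad a_{l+1}-a_l=\Oo(l^{-3/2}).
\end{equation}

\section{Estimates of the cubic exponential sums}

Fix $\epsilon=(1-2\beta)/20$. We call an integer $k$ {\it admissible} if, with
$L=2^k$, there are coprime integers $a,q$ such that
\begin{equation}\label{eq:adm}
|6\omega-a/q|\le q^{-2},\qquad L^{1+\epsilon}\le q\le L^{1+2\epsilon}.
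\end{equation}
In this section and the next one $k$ is large and admissible, and the constants
do not depend on $k$ or $q$. We denote by $\|x\|_\T$ the distance from $x$ to
$\Z$, by $\sigma_0(n)$ the number of divisors of $n$, and by $\varphi$ Euler's
function. The letter $\wp$ stands for a prime. We recall a special case of
Shiu's theorem.

\begin{lem}[\cite{Sh}]
Let $0<\theta<1/2$ and let $f$ be multiplicative with $0\le f\le\sigma_0$. If
$X$ is large, $X^\theta<y\le X$, $m<y^{1-\theta}$ and $(b,m)=1$, then
$$\sum_{\substack{X-y<n\le X\\ n\equiv b\ ({\rm mod}\ m)}}f(n)\le
\frac{C_\theta\,y}{\varphi(m)\log X}
\exp\Bigl(\sum_{\wp\le X}\frac{f(\wp)}\wp\Bigr).$$
\end{lem}

It is essential that the power of $k$ in the next estimate is less than one.

\begin{lem}
For $1\le M_1,M_2\le4L$ and $L^{-1}\le\delta\le1$ we have
$$\#\{1\le h_1\le M_1,\ 1\le h_2\le M_2:\ \|6\omega h_1h_2\|_\T\le\delta\}
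\le C\delta\bigl(k^{1/2}M_1M_2+L^{1+4\epsilon}\bigr).$$
\end{lem}

\begin{proof}
Let $\Delta(n)$ be the largest number of divisors of $n$ in an interval
$(x,2x]$. Clearly $\Delta(vn)\le\sigma_0(v)\Delta(n)$. We estimate $\Delta$ by
the method of Hooley \cite{Ho}. The Fourier transform of $(1-|t|)_+$ is
non-negative and exceeds $1/2$ on $[-1,1]$. Hence
$$\Delta(n)\le2\int_{-1}^1f_t(n)\,dt,\qquad
f_t(n)=\Bigl|\sum_{d|n}d^{it}\Bigr|.$$
The function $f_t$ is multiplicative, and
$f_t(\wp)\le\sqrt2\bigl(1+\frac12\cos(t\log\wp)\bigr)$. Up to a bounded term,
$\sum_{\wp\le X}\wp^{-1}\cos(t\log\wp)$ is the logarithm of the modulus of the
Riemann zeta function at $1+1/\log X+it$. For $|t|\le1$ it is therefore at most
$\log(1/|t|)+C$. Since $|t|^{-1/\sqrt2}$ is integrable on $[-1,1]$, under the
conditions of Lemma 1 we get
\begin{equation}\label{eq:Delta}
\sum_{\substack{X-y<n\le X\\ n\equiv b\ ({\rm mod}\ m)}}\Delta(n)
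\le\frac{Cy}{\varphi(m)}(\log X)^{\sqrt2-1}.
\end{equation}

Let $Q=qL^\epsilon\le L^{1+3\epsilon}$ and consider an interval
$(jQ,(j+1)Q]\subset(0,33L^2]$. On it $n(6\omega-a/q)$ varies by at most
$Q/q^2\le\delta$. So the condition $\|6\omega n\|_\T\le\delta$ implies
$an\equiv b\pmod q$, where $b$ belongs to a set of at most $5\delta q$
consecutive integers.

Fix $b$ and let $v=(b,q)$. Then $n=vn'$, where $n'$ lies in a reduced class
modulo $q/v$ and in an interval of length $Q/v=(q/v)L^\epsilon$. Thus
\eqref{eq:Delta} applies with $\theta=\epsilon/3$. As
$q/\varphi(q)\le C\log k$, the sum of $\Delta(n)$ over these $n$ is at most
$C\sigma_0(v)(Q/q)k^{\sqrt2-1}\log k$. Moreover, since
$\delta q\ge L^\epsilon$,
$$\sum_b\sigma_0((b,q))\le\sum_{v|q}\Bigl(\frac{5\delta q}v+1\Bigr)
\le C\delta q\log k.$$
Summing over $b$ and $j$, and using $\sqrt2-1<1/2$, we obtain
$$\sum_{n\le x,\ \|6\omega n\|_\T\le\delta}\Delta(n)\le C\delta k^{1/2}(x+Q),
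\qquad x\le32L^2.$$
The number of pairs with $2^{j-1}<h_1\le2^j$ is bounded by this sum with
$x=2^jM_2$. It remains to sum over $1\le2^j<2M_1$.
\end{proof}

For $0\le j\le k$ let $\D_j$ be the partition of the integers in $[L,2L)$ into
$2^j$ intervals of equal length. For an interval $I\subset[L,2L)$ put
$$S_I(\tau)=\sum_{l\in I}\alpha_lz^l,\qquad|S_I|^2=\sum_hc_I(h)z^h.$$
We write $\|\cdot\|_p$ for the norm of $L^p(\T,d\tau)$.

\begin{lem}
We have
\begin{gather}
\sum_{I\in\D_j}\|S_I\|_2^2\le Ck^{-2\beta},\qquad
\sum_{I\in\D_j}\|S_I\|_4^4\le Ck^{1/2-4\beta}2^{-j(1-4\epsilon)},
\label{eq:L4}\\
\sum_{1\le h\le N}|c_I(h)|^2\le Ck^{3/2}N/L\qquad\text{for }N\ge L^{4\epsilon}.
\label{eq:low}
\end{gather}
\end{lem}

\begin{proof}
The first bound follows from Parseval's identity and \eqref{eq:H2}. Let
$M=2^{-j}L$ and
$$Z_t(\tau)=\sum_{l\in\Z}\chi\Bigl(\frac{l-t}M\Bigr)e(l\tau-\omega l^3),
\qquad t\in\Z.$$
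By M.~Riesz's theorem, the Fourier projections onto intervals are uniformly
bounded in $L^4(\T)$. The multiplier $\overline{\hat V_k(l)}$ has norm
$\Oo(k^{-\beta})$, and the factor $a_l$ in \eqref{eq:alpha} is removed by
partial summation. Hence $\|S_I\|_4\le Ck^{-\beta}L^{-1/2}\|Z_t\|_4$ for every
$t\in I\in\D_j$, and
$$\sum_{I\in\D_j}\|S_I\|_4^4\le\frac{Ck^{-4\beta}}{L^2M}
\sum_{t\in\Z}\chi\Bigl(\frac t{2L}\Bigr)\|Z_t\|_4^4.$$

Expand $\|Z_t\|_4^4$ as a sum over the quadruples
$l,\,l+h_1,\,l+h_2,\,l+h_1+h_2$, and put $l=t+s$. Then $|s|\le2M$ and
$|h_1|,|h_2|\le4M$. Each term depends on $t$ only through the factor
$e(-6\omega h_1h_2t)$. Summing first in $t$, we bound the right hand side by
$$\frac{Ck^{-4\beta}}L\sum_{|h_1|,|h_2|\le4M}
\bigl(1+L\|6\omega h_1h_2\|_\T\bigr)^{-2}
\le\frac{Ck^{-4\beta}}L\Bigl(M+\frac{k^{1/2}M^2}L+L^{4\epsilon}\Bigr).$$
Here the term $M$ accounts for $h_1h_2=0$, and we applied Lemma 2 with dyadic
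$\delta$. This proves \eqref{eq:L4}.

Next, $c_I(h)=\sum_{l,\,l+h\in I}\alpha_{l+h}\bar\alpha_l$ vanishes for
$h\ge L$, so we may assume $N\le L$. We write the Fourier coefficients of $V$
as integrals against $V_k$ and remove $a_{l+h}\bar a_l$ by partial summation.
Weyl differencing then gives
$$|c_I(h)|^2\le\frac C{L^2}\sup_{I',\theta}
\Bigl|\sum_{l\in I'}e(3\omega hl^2+\theta l)\Bigr|^2
\le\frac C{L^2}\sum_{|h'|\le L}\min\bigl(L,\|6\omega hh'\|_\T^{-1}\bigr),$$
where $I'$ runs over the subintervals of $I$ and $\theta\in\R$. By Lemma 2 with
dyadic $\delta$, the sum over $h\le N$ is at most
$CL^{-2}k(k^{1/2}NL+L^{1+4\epsilon})$. This proves \eqref{eq:low}.
\end{proof}

\section{Asymptotics of the transfer matrices}

For an interval of integers $I=[a,a')$ let $G_I=G_{a'-1}\cdots G_a$. In this
section we prove the following law of large numbers.

\begin{prop}
Let $K<K'\le2K$ and assume that all $k\in[K,K')$ are admissible. Then, as
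$K\to\infty$,
$$\int_\T\max_{2^K\le l\le2^{K'}}\Bigl|\log\|G_{[2^K,l)}\|
-\frac12\sum_{2^K\le j<l}|\alpha_j|^2\Bigr|\,d\tau=o(K^{1-2\beta}).$$
\end{prop}

We begin with a single scale $k$. Set
$$p=2+10\epsilon\in(2,5/2],\qquad r=4/p\in(1,2).$$
The elements of $\D_0\cup\dots\cup\D_k$ will be called dyadic intervals. For
such $I$ define
$$A_I=\frac12\sum_{l\in I}|\alpha_l|^2+\sum_{l,l'\in I,\ l'<l}
\alpha_l\bar\alpha_{l'}z^{l-l'},\qquad
\Gamma_I=\sum_{I'\subset I\ {\rm dyadic}}
\Bigl(\frac{|I|}{|I'|}\Bigr)^\epsilon|A_{I'}|^{p/2}.$$
Notice that $\Re A_I=\frac12|S_I|^2$. Let $Y_I$ be the maximum of
$\log\|G_{I'}\|$ over all initial segments $I'$ of $I$. The next lemma is a
dyadic form of an argument from the theory of rough paths \cite{Ly}, \cite{Da}.

\begin{lem}
For every $\tau$, every dyadic $I$ and every $w\in\C\setminus\{0\}$ we have
$Y_I\le C(\Gamma_I^{1/p}+\Gamma_I)$ and
\begin{equation}\label{eq:exp}
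\log\frac{|G_Iw|}{|w|}=\Re\Bigl(S_I\frac{\bar w}w\Bigr)
-\frac12\Re\Bigl(S_I^2\frac{\bar w^2}{w^2}\Bigr)+\frac12|S_I|^2+\Oo(\Gamma_I).
\end{equation}
\end{lem}

\begin{proof}
Put $E_I=1+A_I+S_I\J$. If $I_1,I_2$ are the left and right halves of $I$, then
$$S_I=S_{I_1}+S_{I_2},\qquad A_I=A_{I_1}+A_{I_2}+S_{I_2}\overline{S_{I_1}},
\qquad\Gamma_{I_1}+\Gamma_{I_2}\le2^{-\epsilon}\Gamma_I.$$
Suppose that $\Gamma_I\le1$. Since $|S_{I_j}|^2\le2|A_{I_j}|$ and $p\le3$, we
get
$$\|E_{I_2}E_{I_1}-E_I\|\le C_0\Gamma_I.$$
For an interval with one element, $\|G_I-E_I\|\le C_0\Gamma_I$. Take
$C_1=C_0/(1-2^{-\epsilon/2})$, and then $\eta\in(0,1)$ with
$1+3\eta^{1/p}+C_1\eta\le2^{\epsilon/2}$. We claim that
\begin{equation}\label{eq:davie}
\|G_I-E_I\|\le C_1\Gamma_I\qquad\text{if }\Gamma_I\le\eta.
\end{equation}
Indeed, if this holds for $I_1$ and $I_2$, then $\|G_{I_1}\|$ and $\|E_{I_2}\|$
are at most $2^{\epsilon/2}$, and
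$$\|G_I-E_I\|\le2^{\epsilon/2}C_1(\Gamma_{I_1}+\Gamma_{I_2})+C_0\Gamma_I
\le C_1\Gamma_I.$$

Let $\Gamma_I\le\eta$. Then \eqref{eq:exp} follows from \eqref{eq:davie} by
expanding the logarithm. An initial segment of $I$ is a disjoint union of
dyadic intervals $I'$, with at most one of each length $2^{-j}|I|$. For these,
$\Gamma_{I'}\le2^{-\epsilon j}\Gamma_I$ and
$\log\|G_{I'}\|\le C\Gamma_{I'}^{1/p}$. Hence $Y_I\le C\Gamma_I^{1/p}$.

Now let $\Gamma_I>\eta$. Since $\sum_{I'\subset I}\Gamma_{I'}\le C\Gamma_I$, at
most $C\Gamma_I$ dyadic intervals $I'\subset I$ have $\Gamma_{I'}>\eta$. For
large $k$ none of them is a single point. So the maximal dyadic intervals with
$\Gamma_{I'}\le\eta$ partition $I$ into at most $2C\Gamma_I$ pieces. The
previous case gives $Y_I=\Oo(\Gamma_I)$. Since also
$|S_I|\le2\Gamma_I^{1/p}$, every term in \eqref{eq:exp} is $\Oo(\Gamma_I)$.
\end{proof}

The function $A_I$ is a polynomial in $z$ with real constant term. Thus
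M.~Riesz's theorem gives $\|A_I\|_s\le C_s\|S_I\|_{2s}^2$ for $1<s<\infty$. By
\eqref{eq:L4} and H\"older's inequality,
\begin{align*}
\sum_{I\in\D_j}\bigl\||A_I|^{p/2}\bigr\|_1
&\le C\Bigl(\sum\|S_I\|_2^2\Bigr)^{1-5\epsilon}
\Bigl(\sum\|S_I\|_4^4\Bigr)^{5\epsilon}
\le Ck^{5\epsilon/2-\beta p}2^{-4\epsilon j},\\
\sum_{I\in\D_j}\bigl\||A_I|^{p/2}\bigr\|_r
&\le C2^{j(1-p/4)}\Bigl(\sum\|S_I\|_4^4\Bigr)^{p/4}
\le Ck^{p/8-\beta p}2^{-2\epsilon j}.
\end{align*}
Summing the first estimate over $j\ge m$, we obtain
\begin{equation}\label{eq:Gamma}
\sum_{I\in\D_m}\|\Gamma_I\|_1\le Ck^{5\epsilon/2-\beta p}2^{-4\epsilon m}.
\end{equation}
For $I=[L,2L)$ write $Y_k=Y_I$. The two estimates and Lemma 4 yield
\begin{equation}\label{eq:Y}
\|Y_k\|_r\le C\bigl(\|\Gamma_I\|_1^{1/p}+\|\Gamma_I\|_r\bigr)
\le Ck^{5\epsilon/4}\bigl(k^{-\beta}+k^{1/4-2\beta}\bigr).
\end{equation}

Next we use the analyticity in $z$. Until the end of this section we replace
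$\alpha_l$ by $0$ for $l<2^K$. Let $w_1\in\{1,i\}$, $w_{l+1}=G_lw_l$ and
$B_l=z^l\bar w_l/w_l$. This is the Szeg\H o recursion (see \cite{S2}):
\begin{equation}\label{eq:szego}
w_{l+1}=\frac{1+\alpha_lB_l}{\sqrt{1-|\alpha_l|^2}}\,w_l,\qquad
B_{l+1}=z\,\frac{B_l+\bar\alpha_l}{1+\alpha_lB_l}.
\end{equation}
By induction, $w_l$ is a polynomial in $z$ of degree less than $l$, and $B_l$
is a finite Blaschke product with $B_l(0)=0$. For $k\in[K,K')$ and $L=2^k$ set
$$f_k=\log\frac{|w_{2L}|}{|w_L|}-\frac12\sum_{L\le l<2L}|\alpha_l|^2.$$
Let $\E_j$ be the conditional expectation for the partition of $[0,1)$ into
$2^j$ equal intervals. We show that $f_k$ oscillates essentially only on scales
close to $2^{-k}$.

\begin{lem}
Let $m=\lceil\epsilon^{-1}\log_2K\rceil$. Then
$$\|f_k-\E_{k+8m}f_k\|_1+\|\E_{k-8m}f_k\|_1\le CK^{-3}.$$
\end{lem}

\begin{proof}
Up to a constant, $f_k$ is a sum of at most $3L$ functions
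$\pm\log|e(\tau)-z_j|$. Their moduli of continuity in $L^1$ are
$\Oo(h\log(1/h))$, uniformly in $z_j\in\C$. So the first term is at most
$Ck2^{-8m}$.

For the second term, let $N=2^{k-4m}$ and $\varrho=1-1/N$. Consider
$${\mathcal I}_l=-\int_\T\log\bigl(1-|B_l(\varrho z)|^2\bigr)\,d\tau.$$
We have
$$1-\Bigl|\frac{B_l+\bar\alpha_l}{1+\alpha_lB_l}\Bigr|^2
=\frac{(1-|\alpha_l|^2)(1-|B_l|^2)}{|1+\alpha_lB_l|^2}.$$
The function $\log|1+\alpha_lB_l|$ is harmonic in the unit disc and vanishes at
$0$. Also $-\log(1-\varrho^2x)\le-\varrho^2\log(1-x)$ for $0\le x<1$. Hence
\eqref{eq:szego} gives
${\mathcal I}_{l+1}\le\varrho^2({\mathcal I}_l+C/l)$. Since
${\mathcal I}_1\le\log N$, we deduce for $L\le a<2L$ that
\begin{equation}\label{eq:B}
\|B_a(\varrho\,\cdot)\|_2^2\le{\mathcal I}_a\le C\bigl(ke^{-L/N}+N/L\bigr)
\le Ck2^{-4m}.
\end{equation}

For $I\in\D_m$ with first element $a$, introduce the polynomial
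$s_I=z^{-a}S_I$. Then $S_I\bar w_a/w_a=B_as_I$. By \eqref{eq:exp} and
\eqref{eq:Gamma}, we have $\|f_k-\sum_{I\in\D_m}\Psi_I\|_1\le CK^{-3}$, where
$$\Psi_I=\Re\Bigl(B_as_I-\frac12B_a^2s_I^2\Bigr)
+\frac12\sum_{h\ne0}c_I(h)z^h.$$
By \eqref{eq:L4}, $\|s_I\|_4^2\le Ck^{1/4}$ and $\|\Psi_I\|_2\le Ck^{1/4}$.

Let ${\mathcal P}$ be the convolution with the Poisson kernel $\Pi_\varrho$. It
acts on the first part of $\Psi_I$ by evaluation at $\varrho z$. We estimate
this part by the Cauchy--Schwarz inequality, \eqref{eq:B} and $|B_a|\le1$. On
the second part ${\mathcal P}$ multiplies $c_I(h)$ by $\varrho^{|h|}$, and
\eqref{eq:low} gives
$\sum_{h\ge1}\varrho^{2h}|c_I(h)|^2\le Ck^{3/2}N/L$ by partial summation.
Altogether,
$$\|{\mathcal P}\Psi_I\|_1\le Ck2^{-2m}.$$
If $|\vartheta|\le1$ and $\vartheta=\E_{k-8m}\vartheta$, then
$\|\vartheta(\cdot+h)-\vartheta\|_2^2\le4\cdot2^{k-8m}|h|$. Therefore
$$\|\vartheta-{\mathcal P}\vartheta\|_2^2\le4\cdot2^{k-8m}
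\int_{-1/2}^{1/2}|h|\,\Pi_\varrho(h)\,dh\le Ck2^{-4m}.$$
By duality,
$$\|\E_{k-8m}(\Psi_I-{\mathcal P}\Psi_I)\|_1\le\|\Psi_I\|_2
\sup_\vartheta\|\vartheta-{\mathcal P}\vartheta\|_2\le Ck2^{-2m}.$$
There are $2^m$ intervals $I$, so
$\|\E_{k-8m}f_k\|_1\le C(K^{-3}+k2^{-m})\le CK^{-3}$.
\end{proof}

\begin{proof}[Proof of Proposition 2]
Put $d_k=(\E_{k+8m}-\E_{k-8m})f_k$. By Lemma 5,
$\sum_k\|f_k-d_k\|_1\le CK^{-2}$. When $k$ runs through one residue class
modulo $16m$, the $d_k$ are martingale differences. Since $1<r<2$, the
inequalities of Doob and Burkholder bound the $L^r$ norm of their maximal
partial sum by $C(\sum\|d_k\|_r^r)^{1/r}$.

We have $|f_k|\le Y_k+Ck^{-2\beta}$ and $1/r=1/2+5\epsilon/2$. Summing over the
$16m$ classes and applying \eqref{eq:Y}, we get
$$\Bigl\|\max_{n\le K'}\Bigl|\sum_{K\le k<n}f_k\Bigr|\Bigr\|_1
\le CK^{4\epsilon}\bigl(K^{1/2-\beta}+K^{3/4-2\beta}\bigr).$$
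By the choice of $\epsilon$, this is $o(K^{1-2\beta})$. The same bound holds
for $\|\max_kY_k\|_1\le(\sum\|Y_k\|_r^r)^{1/r}$, which takes care of the values
of $l$ between powers of two. Finally, $\log\|G_{[2^K,l)}\|$ differs by at most
$\log\sqrt2$ from the larger of the two values of $\log|w_l|$ obtained for
$w_1=1$ and $w_1=i$.
\end{proof}

\section{Absolutely continuous spectrum of $H$}

We adapt the argument of Last and Simon \cite{LS} to our setting. Let $\psi_D$
and $\psi_N$ be the solutions with $(\psi(0),\psi'(+0))$ equal to $(0,1)$ and
$(1,0)$. Let $u_D,u_N$ be the corresponding functions $u$. Denote by
$\mu_D,\mu_N$ the spectral measures of the Dirichlet and Neumann operators on
$(0,\infty)$, written in the variable $\tau$.

\begin{lem}
For $\sharp=D,N$ and all large $n$ we have
$\int_{[0,1]}|u_\sharp(n)|^2d\mu_\sharp(\tau)\le C$.
\end{lem}

\begin{proof}
Let $\delta>0$ be small and $n\ge\delta^{-2}$. On $\Omega=[n,n+\delta\sqrt n]$
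we have $u(x)=u(n)(1+\Oo(\delta))$ by \eqref{eq:u}, and
$$\zeta(x+\tau)=(Fn)^{-1/4}e^{i\phi(x)/2}e^{i(\phi(n+\tau)-\phi(n))/2}
\bigl(1+\Oo(\delta)\bigr).$$
The function $f=n^{-1/4}e^{i\phi/2}{\bf 1}_\Omega$ does not depend on $\tau$,
and $\|f\|^2=\delta$. Since $\int_\Omega e^{i\phi}dx=\Oo(n^{-1/2})$, we get
$$\Bigl|\int f\psi_\sharp\,dx\Bigr|
=F^{-1/4}|u_\sharp(n)|\bigl(\delta+\Oo(\delta^2)\bigr).$$
We fix $\delta$ small enough and apply Parseval's identity
$\int|\int f\psi_\sharp\,dx|^2d\mu_\sharp=\|f\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $\mu$ be the measure on $[0,1]$ whose density is the minimum of the
densities of the absolutely continuous parts of $\mu_D$ and $\mu_N$. The Weyl
functions satisfy $m_N=-1/m_D$, so on $[0,1]$ the measure $\mu$ is equivalent
to the absolutely continuous part of $\mu_D$.

The map $\Phi_n:(\psi(0),\psi'(+0))\mapsto u(n)$ has determinant of modulus
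$1/4$, hence $\|\Phi_n^{-1}\|=4\|\Phi_n\|$. By Lemma 6 and the Cauchy--Schwarz
inequality, $\int\|\Phi_{n'}\Phi_n^{-1}\|\,d\mu\le C$. Consequently,
\begin{equation}\label{eq:LS}
\int\|\tilde T_{l'-1}\cdots\tilde T_l\|\,d\mu\le C
\qquad\text{for all large }l<l'.
\end{equation}

Since $\omega$ is irrational, $|6\omega-a/q|\le q^{-2}$ holds for infinitely
many reduced fractions $a/q$. For such $q$ set
$$K=\Bigl\lceil\frac{\log_2q}{1+2\epsilon}\Bigr\rceil,\qquad
K'=K+\lfloor\delta K\rfloor,$$
with a fixed $\delta\in(0,\epsilon/2)$. If $q$ is large, all $k\in[K,K')$
satisfy \eqref{eq:adm}. By \eqref{eq:H1} and \eqref{eq:alpha}, we can choose
$\delta$ so small that, for some $c_1>0$,
$$2c_1K^{1-2\beta}\le\frac12\sum_{2^K\le l<2^{K'}}|\alpha_l|^2
\le\frac K{100}.$$
By Proposition 2, outside a set of $\tau$ whose Lebesgue measure tends to zero
as $q\to\infty$, we have
$$\max_{2^K\le l\le2^{K'}}\|G_{[2^K,l)}\|\le e^{K/50},\qquad
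\|G_{[2^K,2^{K'})}\|\ge\exp(c_1K^{1-2\beta}).$$
For these $\tau$ we write, with an ordered product,
$$\tilde T_{2^{K'}-1}\cdots\tilde T_{2^K}=G_{[2^K,2^{K'})}
\prod_{2^K\le l<2^{K'}}\Bigl(1+G_{[2^K,l+1)}^{-1}(\tilde T_l-G_l)
G_{[2^K,l)}\Bigr).$$
By \eqref{eq:G}, the last product is $1+\Oo(e^{K/25}2^{-K/8})=1+o(1)$. So the
norm of the left hand side tends to infinity in Lebesgue measure, and hence
almost everywhere along a subsequence. Fatou's lemma and \eqref{eq:LS} give
$\mu=0$.

A Dirichlet condition at $0$ changes the resolvent of $H$ by an operator of
rank one, and the operator on $(-\infty,0)$ has discrete spectrum. Thus $H$ has
no absolutely continuous part in $[0,F]$. By \eqref{eq:shift} we conclude that
$\sigma_{\rm ac}(H)=\emptyset$.

It remains to show that $F\tau\in\sigma(H)$ for $\tau\in[0,1]$. We have
$T_l=1+\Oo(l^{-1/2})$. So for fixed $N$ and large $l$, a solution with
$|u(n_l)|=1$ satisfies $|u|\asymp1$ on $[n_l,n_{l+N}]$, with constants
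independent of $N$. Let $\tilde\chi$ be $\chi$ rescaled to this interval, whose
length is of order $Nl$. By \eqref{eq:L2}, $\|\tilde\chi\psi\|^2\ge cN$ and
$\|(H-F\tau)\tilde\chi\psi\|^2\le C/N$. Letting $N\to\infty$, we obtain a Weyl
sequence.
\end{proof}

\section{Embedded eigenvalues of $H(F,\lambda)$}

In this section we return to the operator \eqref{eq:KP} and examine the
energies left undecided by \eqref{eq:FL}.

\begin{thm}
Let $F\in\pi^2\Q$ and $R>0$. Then $H(F,\lambda)$ has purely absolutely
continuous spectrum for all but finitely many $\lambda\in[-R,R]$.
\end{thm}

\begin{proof}
Write $\omega=a/q$ in lowest terms, and apply Section 2 to
$V=\lambda(\sum\delta_n-dx)$. By \eqref{eq:FL} and \eqref{eq:shift}, it
suffices to fix $\tau=m/q$ with $0\le m<q$, and to show that $F\tau$ is an
eigenvalue of $H_0+V$ for only finitely many $\lambda\in[-R,R]$. By
\eqref{eq:L2}, an eigenfunction has $u(n_l)\to0$. Set
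$${\mathcal M}_j=T_{jq+q-1}\cdots T_{jq},\qquad
{\mathcal G}=\frac1{\sqrt{2Fq}}\sum_{l=0}^{q-1}
e\Bigl(\frac{ml-al^3}q\Bigr).$$
The substitution $l\mapsto-l$ shows that ${\mathcal G}$ is real.

Suppose that ${\mathcal G}=0$ (compare \cite{FL}). Then the sum of
$\gamma_le(l\tau)$ over $jq\le l<jq+q$ is $\Oo(j^{-3/2})$. Multiplying the
relations \eqref{eq:red} as in \eqref{eq:prod}, we get
$$Q_{jq+q}^{-1}{\mathcal M}_jQ_{jq}=1+i\theta_j+\Oo(j^{-9/8}),\qquad
\theta_j\in\R,\quad\theta_j=\Oo(j^{-1}).$$
So no non-zero solution has $u(n_l)\to0$, and there is no eigenvalue.

Now let ${\mathcal G}\ne0$. We regard $T_l$ as a real $2\times2$ matrix. By
\eqref{eq:u} its entries extend to entire functions of $\lambda$, which are
bounded for $|\lambda|\le R+1$ uniformly in $l$. The matrix
$T_l-1-\gamma_le(l\tau)\J$ has the same properties and vanishes at $\lambda=0$.
By Proposition 1 it is $\Oo(l^{-1})$ on the real diameter of this disc. By the
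two constants theorem and Schwarz's lemma, it is $\Oo(|\lambda|l^{-3/4})$ in a
fixed convex complex neighborhood $\Lambda$ of $[-R,R]$. Therefore
$${\mathcal M}_j=1+\lambda j^{-1/2}\bigl({\mathcal G}{\mathcal R}
+\Oo(j^{-1/4})\bigr),\qquad\lambda\in\Lambda,$$
where ${\mathcal R}$ is the matrix of the reflection $e^{3\pi i/4}\J$. Its
eigenvectors are $e^{3\pi i/8}$ and $ie^{3\pi i/8}$.

Fix a sign. Let
$\Lambda_\pm=\{\lambda\in\Lambda:\ \pm\Re\lambda>|\lambda|/2\}$ and
$s=\pm|{\mathcal G}|\lambda$. Order the two eigenvectors so that in this basis
$${\mathcal M}_j=1+sj^{-1/2}\bigl({\rm diag}(1,-1)+\Oo(j^{-1/4})\bigr).$$
On the directions $(\xi,1)$, $|\xi|\le1$, the matrix ${\mathcal M}_j^{-1}$ acts
by a holomorphic map
$$\xi\longmapsto(1-2sj^{-1/2})\xi+\Oo(|s|j^{-3/4}).$$
There is $j_0$, independent of $\lambda\in\Lambda_\pm$, such that for
$j\ge j_0$ this map sends the disc $|\xi|\le1/4$ into itself with Lipschitz
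constant at most $1-|s|j^{-1/2}/2$. Hence the backward iterates converge to
directions $(\xi_j(\lambda),1)$ with $|\xi_j|\le1/4$, and ${\mathcal M}_j$ maps
each of them to the next one. By Vitali's theorem $\xi_j$ is holomorphic in
$\Lambda_\pm$.

For real $\lambda$, the solution following these directions tends to zero,
because its second component is multiplied at each step by
$1-sj^{-1/2}+\Oo(sj^{-3/4})$. As $\det{\mathcal M}_j=1$, it is the only such
solution up to a factor.

Choose a non-integer $x_0$ so negative that the form of $H_0+V-F\tau$ on
$(-\infty,x_0)$ is coercive for all complex $|\lambda|\le R+1$. The solution
which is square integrable near $-\infty$ and equals $1$ at $x_0$ is then
holomorphic in $\lambda$. Let $(y_1(\lambda),y_2(\lambda))$ be the coordinates
of its vector $u(n_{j_0q})$ in our basis. If $F\tau$ is an eigenvalue, then
$$D(\lambda):=y_1(\lambda)-\xi_{j_0}(\lambda)y_2(\lambda)=0.$$

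At $\lambda=0$ this solution is a multiple of ${\rm Ai}(-F^{1/3}t)$,
$t=x+\tau$, which behaves like a multiple of $t^{-1/4}\cos(\phi(t)/2-\pi/4)$.
Thus $u\in e^{i\pi/4}\R$. This line makes the angles $\pi/8$ and $3\pi/8$ with
our axes, so
$$|y_1(0)/y_2(0)|\ge\tan(\pi/8)>1/4.$$
It follows that $D(\lambda)\ne0$ for all small $\lambda\in\Lambda_\pm$. Being
holomorphic in $\Lambda_\pm$, the function $D$ has finitely many zeros in
$\pm(0,R]$.
\end{proof}

\begin{cor}
For every real $\lambda$ outside a countable set, the spectrum of
$H(F,\lambda)$ is purely absolutely continuous for all $F\in\pi^2\Q$, and
purely singular continuous for all $F$ in a dense $G_\delta$ subset of
$(0,\infty)$.
\end{cor}

\begin{proof}
We exclude $\lambda=0$ and the countably many exceptional values given by
Theorem 2. The compactly supported functions in the domain form a core which
does not depend on $F$. Hence $F\mapsto H(F,\lambda)$ is continuous in the
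strong resolvent sense. By a theorem of Simon \cite{S1}, in such a family the
parameters for which there are no eigenvalues form a $G_\delta$ set. This set
contains all positive $F\in\pi^2\Q$, so it is dense. By Baire's theorem, its
intersection with the complement of $\pi^2\Q$ is again a dense $G_\delta$ set,
and there Theorem 1 applies.
\end{proof}

\begin{rem}
For a prescribed $F\notin\pi^2\Q$, Theorem $1$ does not say whether the
singular spectrum is pure point or continuous. We also do not decide whether
exceptional values of $\lambda$ actually occur in Theorem $2$, and our argument
does not cover the endpoint $\beta=1/2$.
\end{rem}

\end{document}
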